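\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\pa}{\partial}
\def\eps{\varepsilon}
\def\sem{\setminus}
\def\lin{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\turn}{turn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

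\begin{document}
\title{The winding field of critical percolation: Green's function, Gaussian free field and Liouville measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the centered winding field of the exploration tree of critical site percolation on the triangular lattice converges to $\sqrt6$ times the Gaussian free field. In the limit, the field and the SLE$_6$ branches of the tree are coupled as in imaginary geometry. For every $\gamma\in(0,2)$, a normalized exponential of the winding field converges to the $\gamma$-Liouville measure of the same free field. We also find the leading order of the maximum. To derive these results, we couple two branches that grow in different domains, and obtain the asymptotics of a winding-weighted Green's function uniformly over all lattice domains.
\end{abstract}

\tableofcontents

\section{Introduction}
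\subsection{Main results}
In \cite{Zhan}, Zhan obtained two-curve Green's functions for SLE by comparison with commuting pairs of curves that arise as flow lines of a Gaussian free field (GFF). As in \cite{LR}, the purpose of such a Green's function is to construct a random measure. In that theory, and in imaginary geometry \cite{Dub,MS1,MS4} in general, the GFF is introduced directly in the continuum. The present paper concerns its lattice origin. We show that the GFF associated with SLE$_6$ is the scaling limit of an explicit function of critical percolation, and we carry out the passage from a Green's function to a measure for this function.

Color the sites of the triangular lattice of mesh $\delta$ black or white, independently with probability $1/2$. A \emph{polygon} is a Jordan domain bounded by lattice edges. A \emph{state} is a triple $s=(D,b,\theta)$, where $D$ is a polygon, the \emph{root} $b$ is an edge of $\pa D$, and $\theta\in\R$ is such that $e^{i\theta}$ is the inward normal at $b$. Let $T$ be the closed lattice triangle in $\lin D$ with base $b$. Let $x$ be its apex, and let $b^L,b^R$ be its left and right sides as seen from $b$. One \emph{step} replaces $s$ by its children, as follows.
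\begin{enumerate}
\item[(S1)] If $x\in D$, set $h(x)=\theta$. The only child is $(D\sem T,b^R,\theta-\frac\pi3)$ if $x$ is black, and $(D\sem T,b^L,\theta+\frac\pi3)$ if $x$ is white.
\item[(S2)] If $x\in\pa D$, then $D\sem T$ has at most two components. Each has exactly one of $b^R,b^L$ on its boundary. It becomes a child with this root, and with angle $\theta-\frac\pi3$ or $\theta+\frac\pi3$, respectively.
\end{enumerate}
Repeating the steps, we get a spanning tree of the triangles of $D$ and a number $h(x)$ for every site $x\in D$. Thus $h(x)-\theta$ is the total turning of the branch that leads to $x$. Up to conventions, these are the exploration tree and the height function of Sheffield \cite{She}, who raised the question of how such height functions are related to the GFF. We regard a function of the sites in $D$ as a function on $\C$ that is constant on the hexagonal cell of each such site and vanishes elsewhere.

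Let $G_D(z,w)\sim-\log|z-w|$ be the Dirichlet Green's function of $D$. The GFF on $D$ is the centered Gaussian field $\Phi$ with covariance $G_D$. Let $\mu_\gamma$ be its Liouville measure, normalized to have Lebesgue measure as its mean (Section \ref{sec-gff}).

\begin{Theorem}\label{main}
Let $D$ be a bounded simply connected domain. Let $(D^\delta,b^\delta,\theta^\delta)$ be states of mesh $\delta$ such that $D^\delta\subset D$, and every compact subset of $D$ lies in $D^\delta$ for small $\delta$. Let $h^\delta$ be their height functions, and let $\Phi^\delta=(h^\delta-\EE h^\delta)/\sqrt6$. The following hold as $\delta\to0$.
\begin{enumerate}
\item[(A)] For every $p>0$, $\Phi^\delta$ converges in law in the Sobolev space $H^{-p}(\C)$ to a GFF $\Phi$ on $D$.
\item[(B)] For $\gamma\in(0,2)$, let $\mu^\delta_\gamma$ be the measure with density $e^{\gamma\Phi^\delta(x)}/\EE[e^{\gamma\Phi^\delta(x)}]$ on the cell of each site $x\in D^\delta$. Then $(\Phi^\delta,\mu^\delta_\gamma)$ converges in law to $(\Phi,\mu_\gamma)$, with the weak topology on measures.
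\item[(C)] $\max_x\Phi^\delta(x)/\log(1/\delta)\to2$ in probability.
\end{enumerate}
\end{Theorem}

No regularity of $\pa D$ is assumed, and the roots are arbitrary. Corollary \ref{IG} shows that $\Phi$ is coupled with the limits of the branches as in imaginary geometry.

The second theorem identifies the two expectations in Theorem \ref{main}. For a state $s=(D,b,\theta)$, let $m$ be the midpoint of $b$. Let $\psi$ map $D$ conformally onto $\HH$ with $\psi(m)=\infty$, and define the harmonic function
$$u_s(z)=-\tfrac\pi2-\arg\psi'(z).$$
The branch of the argument is chosen so that $u_s(z)\to\theta$ as $z\to m$ along the normal. Then $u_s(z)-\theta$ is the total turning of the hyperbolic geodesic from $m$ to $z$. We write $\crad_D(z)$ for the conformal radius.

\begin{Theorem}\label{green}
For a state $s=(D,b,\theta)$ and a site $x\in D$, let $R=\crad_D(x)/\delta$.
\begin{enumerate}
\item[(i)] $\EE[h(x)]-u_s(x)$ is bounded in absolute value by a universal constant, and tends to $0$ as $R\to\infty$.
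\item[(ii)] For every $\lambda\in\R$ there is a slowly varying function $L_\lambda>0$ such that, as $R\to\infty$,
$$\EE[e^{\lambda h(x)}]=(1+o(1))\,e^{\lambda u_s(x)}R^{3\lambda^2}L_\lambda(R).$$
\end{enumerate}
Both limits are uniform in $(s,x)$.
\end{Theorem}

We call the expectation in (ii) the winding-weighted Green's function. We do not prove that $L_\lambda$ has a limit.

The closest earlier results concern the uniform spanning tree, whose winding field is a dimer height function. Kenyon \cite{Ken} proved its convergence to the GFF using the determinantal structure. Berestycki, Laslier and Ray \cite{BLR} gave a robust proof based on Wilson's algorithm, and identified the limit with the field of imaginary geometry. Neither tool is available for percolation. For percolation, the convergence of the interfaces and loops is due to Smirnov \cite{Smi} and Camia and Newman \cite{CN1,CN2}. The winding at a single point was studied in \cite{Sch} for SLE and in \cite{Yao} for percolation arms. Convergence of curves does not by itself give convergence of the field. Each of the $\log(1/\delta)$ scales contributes a term of order one to $h(x)$, and the total error in its conditional mean must be shown to be $o(1)$.

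\subsection{Strategy}
Along the branch to $x$, the process $u_s(x)$ approximates the radial Loewner driving function. It is therefore close to a Brownian motion with speed $6$ over any fixed number of scales. To control all scales together, we grow two branches toward $x$ in different domains, and couple them so that their remaining domains become identical with high probability. The coupling uses the loop representation with disorders from \cite{KhS}. Comparing a state with its mirror image gives Theorem \ref{green} (i). Comparing two arbitrary states gives (ii). This loss of memory plays the role that convergence to the quasi-invariant distribution plays in \cite{Zhan}. Couplings were used to prove ratio limits for arm events in \cite{GPS}.

Next we show that the covariance of $h$ is close to $6G_D$, uniformly in the state. So the conditional variance of $\int fh$ during the exploration is close to a Green energy, which decreases in small steps. This forces the total quadratic variation of the Doob martingale to be almost deterministic, and gives (A) without any computation of higher moments. The argument is a lattice version of the construction of the SLE/GFF coupling in \cite{SS,Dub}.

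For (B), we stop the exploration when all remaining polygons are small. A truncated second moment estimate, in the spirit of \cite{Ber}, shows that $\mu_\gamma^\delta$ is close to its conditional expectation. By Theorem \ref{green}, the latter converges to a local set approximation of $\mu_\gamma$ of the kind used in \cite{APS}.

\subsection{Outline}
Section \ref{sec-prel} fixes notation and states the known results that we use. Section \ref{sec-det} contains deterministic estimates. In Section \ref{sec-couple} we construct the coupling. In Section \ref{sec-green} we prove Theorem \ref{green} and compute the covariance. Theorem \ref{main} is proved in Section \ref{sec-limit}.

\section{Preliminaries}\label{sec-prel}
The letters $c,C$ denote positive constants that do not depend on the mesh, the state or the site. We use the Koebe and Beurling estimates. We also use the RSW estimate: with probability at least $1-CK^{-c}$, an annulus with radii $\rho\ge10\delta$ and $K\rho$ contains a circuit of a prescribed color around its center (see \cite{Wer}).

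\subsection{Branches}
Fix a state $s=(D,b,\theta)$ and a site $x\in D$. Let $d=\dist(x,\pa D)$, $r=\crad_D(x)$ and $R=r/\delta$. Then $\delta/2\le d\le r\le4d$. Let $\phi$ map $D$ conformally onto the unit disc $\D$ with $\phi(x)=0$ and $\phi'(x)>0$. Taking $\psi=i(\phi(m)+\phi)/(\phi(m)-\phi)$, we get
\begin{equation}\label{u-phi}
\phi(m)=-e^{iu_s(x)},\qquad u_s(w)=u_s(x)-\arg\phi'(w)+2\arg\Big(1-\frac{\phi(w)}{\phi(m)}\Big),
\end{equation}
where both arguments vanish at $w=x$.

The \emph{branch} to $x$ is the sequence $s_k=(D_k,b_k,\theta_k)$, $0\le k\le n$, of descendants of $s_0=s$ whose polygons contain $x$. So $x$ is the apex of $s_n$, and $h(x)=\theta_n$. Given $s_0,\dots,s_k$, the colors in $D_k$ are still independent and fair. Hence the branch is a Markov chain, and two children of one state evolve independently. Write $d_k,r_k,\phi_k$ for the above objects in $s_k$, and set
$$u_k=u_{s_k}(x),\qquad t_k=\log(r_0/r_k),\qquad \tau(t)=n\wedge\min\{k:t_k\ge t\}.$$
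Since $d_{k+1}\ge d_k-\delta$, we have $t_{k+1}-t_k\le C$. Also, $|t_n-\log R|\le C$.

Now let $b'\ne b$ be an edge of $\pa D$. By always choosing the child that has $b'$ on its boundary, we get the \emph{chordal exploration} from $b$ to $b'$. This is the usual percolation interface. If the left boundary arc from $b$ to $b'$ is colored black and the right arc white, it crosses only edges whose ends have different colors.

\subsection{Radial SLE$_6$}
Let $W=\sqrt6B$, where $B$ is a standard Brownian motion. The radial SLE$_6$ maps $g_t$ solve $\pa_tg_t=g_t(e^{iW_t}+g_t)/(e^{iW_t}-g_t)$, $g_0(w)=w$. Let $\D_t=g_t^{-1}(\D)$.

\begin{Proposition}\label{SLE}
Consider any sequence of pairs $(s,x)$ with $R\to\infty$. Then $t\mapsto u_{\tau(t)}-u_0$ converges in law to $W$, locally uniformly. Jointly, the domains $\phi_0(D_{\tau(t)})/\phi_0(m)$ converge to $\D_t$ in the Carath\'eodory sense as seen from $0$, locally uniformly in $t$.
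\end{Proposition}

This is the radial form of the convergence of the percolation interface (cf.\ \cite{Wer}). Because uniformity in the domain matters here, we recall how it follows from the chordal form. The chordal theorem says that the conformal image of the chordal exploration converges to chordal SLE$_6$, together with its driving function. It needs no regularity of the boundary. Tightness is given by \cite{KS}, and the limit is identified by Cardy's formula under Carath\'eodory convergence \cite{Smi,BCL,KhS}. (If the rescaled domains are unbounded, Cardy's formula reduces to the bounded case by RSW.)

Choose $b'$ so that $\phi_0(b')$ contains $-\phi_0(m)$. The branch agrees with the chordal exploration to $b'$ until its image leaves a fixed neighborhood of $\phi_0(m)$. Up to that time, chordal and radial SLE$_6$ have the same law after a time change \cite{LSW}. It does not matter whether we remove the curve or its triangles, since every additional point removed is separated from $x$ by a lattice edge. The increments of $u_k$ are $o(1)$ by Lemma \ref{det} (ii) below. So by (\ref{u-phi}), $u_k-u_0$ follows the continuous lift of the driving function. Repeating the argument with the Markov property gives the proposition.

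For $w\in\D_t\sem\{0\}$, let $Y_t=e^{-iW_t}g_t(w)$, and in accordance with (\ref{u-phi}) let
$$U_t(w)=W_t-\arg g_t'(w)+2\arg(1-Y_t).$$

\begin{Lemma}\label{Ito}
Let $0<\eta<G_\D(0,w)$, and let $S$ be the first time that $G_{\D_t}(0,w)=\eta$. Then $\EE[W_S(U_S(w)-U_0(w))]=6(G_\D(0,w)-\eta)$.
\end{Lemma}
\begin{proof}
Loewner's equation and It\^o's formula give
$$d\log g_t'(w)=\frac{1+2Y-Y^2}{(1-Y)^2}\,dt,\qquad d\log(1-Y)=\frac{iY}{1-Y}\,dW+\frac{2Y-Y^2}{(1-Y)^2}\,dt.$$
So the drift of $2\log(1-Y)-\log g_t'(w)$ is $-1$, which is real. Hence $dU=P\,dW$, where $P=\Ree\frac{1+Y}{1-Y}$. On the other hand, $G_{\D_t}(0,w)=-\log|Y_t|$ has derivative $-P$. Up to $S$, $P$ is bounded above and below by positive constants, and so $S$ is bounded. The expectation therefore equals $6\EE\int_0^SP\,dt=6(G_\D(0,w)-\eta)$.
\end{proof}

\subsection{Liouville measure}\label{sec-gff}
Let $\Phi$ be a GFF on $D$. Let $\Phi_\rho$ be its convolution with a smooth radial probability density supported in the disc of radius $\rho$. For $\gamma\in(0,2)$ there is a random measure $\mu_\gamma$, determined by $\Phi$, such that for $f\in C_c(D)$,
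\begin{equation}\label{GMC}
\int f(z)\exp\Big(\gamma\Phi_\rho(z)-\frac{\gamma^2}2\Var\Phi_\rho(z)\Big)dz\to\mu_\gamma(f)\quad\mbox{in }L^1\mbox{ as }\rho\to0.
\end{equation}
Moreover, a.s.\ $\mu_\gamma(D)>0$. See \cite{DS,Ber}.

\section{Deterministic Estimates}\label{sec-det}
Let $\omega$ be a simple piecewise smooth path in $D$ from $m$ to $x$ that starts along the normal. Let $\turn(\omega)$ be its total turning, and $\Delta_\omega\arg\phi$ the total change of $\arg\phi$ along it. Then
\begin{equation}\label{Hopf}
\theta+\turn(\omega)-u_s(x)=\Delta_\omega\arg\phi.
\end{equation}
To see this, note that $\phi$ changes the turning of $\omega$ and of the geodesic from $m$ to $x$ by the same amount, and maps the geodesic to a radius. So the LHS is $\turn(\phi\circ\omega)$. By Hopf's argument, the turning of a simple arc is the sum of its windings around its two endpoints (cf.\ \cite[Section 2]{BLR}). The winding of $\phi\circ\omega$ around $\phi(m)$ is zero, because the path stays in $\D$, starts in the direction of $0$, and ends at $0$. This proves (\ref{Hopf}).

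\begin{Lemma}\label{det}
The following hold for every coloring.
\begin{enumerate}
\item[(i)] $|h(x)-u_k|\le CR$ for $0\le k\le n$.
\item[(ii)] $|u_1-u_0|$ and $t_1$ tend to $0$ uniformly as $R\to\infty$.
\item[(iii)] If $\dist(w,\pa D)\ge3\delta$, then $0\le G_D(z,w)-G_{D\sem T}(z,w)\le C(\delta/\dist(w,\pa D))^{1/2}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Koebe's theorems and the Schwarz lemma, for $z\in D$,
\begin{equation}\label{Koebe}
1-|\phi(z)|\le C\Big(\frac{\dist(z,\pa D)}d\Big)^{1/2},\qquad|\phi'(z)|\le\frac{2(1-|\phi(z)|)}{\dist(z,\pa D)}.
\end{equation}

(i) Since $r_k\le r_0$, it suffices to treat $k=0$. Let $p$ be a point of $\pa D$ nearest to $x$. The oscillation of $\arg\phi$ on the segment $(x,p)$ is at most $C$. On the half near $x$, this follows from the distortion theorem in $B(x,d)$. On the other half, $|\phi|\ge c$, and (\ref{Koebe}) gives the integrable bound $|\phi'(z)|\le C(d|z-p|)^{-1/2}$. Hence a continuous branch of $\arg\phi$ on $D\sem[x,p]$ has oscillation at most $C$.

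Let $\omega$ run from $m$ through the centers of the successive triangles of the branch, and then straight to $x$. Then $\theta+\turn(\omega)=h(x)$. This path meets $[x,p]$ in at most $CR$ connected pieces, so (\ref{Hopf}) gives (i).

(ii) By Beurling's estimate, $\diam\phi(T)\le CR^{-1/2}$. So $F=\phi_0\circ\phi_1^{-1}$ satisfies $F(z)/z\to1$ uniformly on $\D$. In particular, $t_1\to0$. Apply (\ref{Hopf}) to the path that runs from $m$ through the center of $T$ to the midpoint of $b_1$, and then follows the geodesic of $D_1$ to $x$. The LHS is $u_1-u_0$. The $\phi$-image of the path consists of an arc in $\phi(T)$ and the $F$-image of a radius, so the RHS tends to $0$.

(iii) By the maximum principle, the difference is at most $\sup_TG_D(\cdot,w)$. Now use the first inequality of (\ref{Koebe}) with $w$ in place of $x$.
\end{proof}

\section{Coupling of Two Branches}\label{sec-couple}
\subsection{Estimates for one branch}
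\begin{Lemma}\label{moment}
For all $\lambda,t>0$, $\EE[\exp(\lambda\max_{k\le\tau(t)}|u_k-u_0|)]$ is bounded uniformly in $(s,x)$.
\end{Lemma}
\begin{proof}
By the Markov property, it suffices to prove this for one $t>0$, which may depend on $\lambda$. By Proposition \ref{SLE}, we may choose $t$ so small that
$$\PP\Big[\max_{k\le\tau(t)}|u_k-u_0|\ge1\Big]\le q:=e^{-2\lambda}/2$$
for all $(s,x)$ with $R$ large. For large $R$, this bound applies to every state of the branch before $\tau(t)$, and the steps of $u_k$ up to $\tau(t)$ are at most $1$.

Consider the successive times at which $u_k$ has moved by at least $1$ since the previous such time. Let $J$ be the number of these times up to $\tau(t)$. Then $\PP[J\ge j]\le q^j$, and the maximum in the statement is at most $2J+1$. This gives the bound for large $R$. For bounded $R$, use Lemma \ref{det} (i).
\end{proof}

\begin{Lemma}\label{shrink}
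For $\rho\le d$ and $K\ge1$,
$$\PP[\mbox{there is $k$ with }d_k<\rho/K\mbox{ and }D_k\not\subset B(x,\rho)]\le CK^{-c}.$$
\end{Lemma}
\begin{proof}
The event is empty if $\rho/K\le\delta/2$. So, after changing $C$, we may assume that $\rho/K\ge10\delta$. Outside an event of probability $CK^{-c}$, the annulus $\{\rho/K<|z-x|<\rho\}$ contains a black circuit $\mathcal C$ around $x$ and a white circuit around $\mathcal C$.

Color all sites of $\pa D$ black, which does not affect the tree. By induction using (S1) and (S2), each $\pa D_k$ has one of two forms. Either it is monochromatic, or it consists of one black arc and one white arc, and $b_k$ has a black left end and a white right end.

Let $k$ be the first index such that $b_k$ is an edge of $\mathcal C$. Both ends of $b_k$ are black, so all of $\pa D_k$ is black. This cycle meets $\mathcal C$ and cannot meet the white circuit. Hence $D_j\subset B(x,\rho)$ for $j\ge k$. All triangles removed before $s_k$ lie outside $\mathcal C$, so $d_j\ge\rho/K$ for $j\le k$.
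\end{proof}

\subsection{Merging}
\begin{Lemma}\label{merge}
Let $s,s'$ be two states whose polygons contain $B(x,\rho)$, and let $1\le K\le\rho/(10\delta)$. The two branches to $x$ can be coupled so that the following has probability at least $1-CK^{-c}$: they both reach the same rooted polygon, this polygon contains $B(x,\rho/K)$, and all their later rooted polygons agree.
\end{Lemma}
\begin{proof}
A \emph{half-edge} is a segment from the center of a triangle of $D$ to the midpoint of one of its sides. Let $m_*$ be the midpoint of a fixed lattice edge at $x$. Let $\omega$ be uniformly distributed among the sets of half-edges in which $m$ and $m_*$ have odd degree, and all other centers and midpoints have even degree. Then $\omega$ consists of disjoint loops and one path from $m$ to $m_*$. Its law is invariant under the \emph{flip} at any site in $D$, by which we mean addition modulo $2$ of the boundary of the hexagonal cell of that site.

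Until it first enters a triangle with vertex $x$, the path has the law of the branch. Indeed, suppose that it has just crossed $b_k$. If the next apex lies in $D_k$, the flip at the apex preserves the path so far and exchanges the two possible turns. So the turn is fair, as in (S1). If the apex lies on $\pa D_k$, the path cannot leave the component that it enters next. So it enters the one that contains $m_*$, which is the one that contains $x$.

Let $Q$ be a regular lattice hexagon with $B(x,\rho/2)\subset Q$ and $\lin Q\subset B(x,\rho)$. Consider the sets of half-edges of $Q$ that satisfy the parity conditions at all centers and midpoints inside $Q$. Since $Q$ is simply connected, flips at the sites of $\lin Q$ act transitively on these sets. Thus the restriction of $\omega$ to $Q$ is uniform among them, whatever $s$ is. Couple the configurations for $s$ and $s'$ so that they agree in $Q$. Following the two paths backward from $m_*$, we see that their parts after their last entrances into $Q$ coincide. Call this common part $\pi$.

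We may assume that $K$ is large. Let $\rho_1=\rho/\sqrt K$ and $\rho_2=2\rho/K$. By Lemma \ref{shrink}, outside an event of probability $CK^{-c}$, both branches satisfy, for all $k$,
$$d_k<\rho_1\ \Rightarrow\ D_k\subset B(x,\rho/2),\qquad d_k<\rho_2\ \Rightarrow\ D_k\subset B(x,\rho_1/2).$$
By the first implication, every triangle of either branch that meets $B(x,\rho_1)$ belongs to $\pi$. For either branch, let $k$ be the first index with $d_k<\rho_2$. By the second implication, every edge of $\pa D_k$ borders such a triangle. So $D_k$ is the component containing $x$ of the plane minus the triangles of $\pi$ up to the first one that meets $B(x,\rho_2)$. The root $b_k$ is the side through which $\pi$ leaves that triangle. This description is the same for both branches. Finally, $d_k\ge\rho_2-\delta\ge\rho/K$, and afterwards both branches follow $\pi$.
\end{proof}

\section{Green's Functions}\label{sec-green}
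\subsection{One point}
Define
$$H(s,x)=\EE[h(x)]-u_s(x),\qquad\Gamma_\lambda(s,x)=\EE[e^{\lambda(h(x)-u_s(x))}].$$
These quantities are translation invariant, and do not change if $\theta$ is shifted by $2\pi$. We omit $x$ when it is fixed. By Lemma \ref{det} (i), $H$ and $\log\Gamma_\lambda$ are bounded when $R$ is bounded.

\begin{proof}[Proof of Theorem \ref{green}]
(i) Let $\lin s$ be the reflection of $s$ in a lattice line through $x$. Reflecting the configuration and exchanging the colors gives $H(\lin s)=-H(s)$. For $\tau=\tau(t)$, the Markov property gives
$$H(s)=\EE[u_\tau-u_0]+\EE[H(s_\tau)].$$
By Lemma \ref{merge}, we may fix $t$ so large that, for large $R$, the branches from $s$ and $\lin s$ can be coupled to have the same rooted polygon at their times $\tau(t)$ with probability at least $1/2$. Subtracting the identities for $s$ and $\lin s$, we get
\begin{equation}\label{contract}
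|H(s)|\le|\EE[u_\tau-u_0]|+\tfrac12\sup|H(s')|,
\end{equation}
where the supremum is over states whose value of $R$ lies in $[e^{-t-1}R,e^{-t}R]$. By Proposition \ref{SLE} and Lemma \ref{moment}, the first term on the RHS is bounded, and tends to $0$ uniformly as $R\to\infty$. Iterating (\ref{contract}) shows that $H$ is bounded. Then (\ref{contract}) shows that $\limsup_{R\to\infty}|H|$ is at most half of itself, and so equals $0$.

(ii) Let $F(s)=R^{-3\lambda^2}\Gamma_\lambda(s)$. Let $\mathcal S(y)$ be the set of states with $\log R\in[y,y+1]$. Let $F^+(y)$ and $F^-(y)$ be the supremum and infimum of $F$ on $\mathcal S(y)$. Fix a large $t$. For $s\in\mathcal S(y+t)$, let $\tau$ be the first $k$ with $\log(r_k/\delta)\le y+1$. For large $y$ we have $s_\tau\in\mathcal S(y)$, and
$$F(s)=\EE[ZF(s_\tau)],\qquad Z:=\exp(\lambda(u_\tau-u_0)-3\lambda^2t_\tau).$$
By Proposition \ref{SLE} and Lemma \ref{moment}, $\EE[Z]=1+o(1)$ uniformly as $y\to\infty$. Hence
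\begin{equation}\label{lower}
F^-(y+t)\ge(1-o(1))F^-(y).
\end{equation}

Take $s,s'\in\mathcal S(y+t)$, with weights $Z,Z'$. If $t$ was chosen large enough, Lemma \ref{merge} gives a coupling in which the event $E$ that the two stopped rooted polygons agree has probability at least $1/2$. Let $Z_*=(Z\wedge Z'){\bf 1}_E$. Since $\log Z$ and $\log Z'$ are tight, $\EE[Z_*]\ge c_0$ for some $c_0\in(0,1)$ depending only on $\lambda$ and $t$. Therefore
\begin{align*}
F(s)-F(s')&\le\EE[Z-Z_*]F^+(y)-\EE[Z'-Z_*]F^-(y)\\
&\le(1-c_0)(F^+(y)-F^-(y))+o(1)F^+(y).
\end{align*}
Together with (\ref{lower}), this shows that the locally bounded function $q=F^+/F^--1$ satisfies
$$q(y+t)\le(1-c_0+o(1))q(y)+o(1).$$
Thus $q(y)\to0$. Let $L_\lambda(R)=F^-(\log R)$. This function is slowly varying, because $\mathcal S(y)$ and $\mathcal S(y')$ intersect whenever $y$ is large and $|y-y'|\le1/2$.
\end{proof}

Applying (ii) over successive unit scales, we find that for every $\eps>0$ there is $C=C(\lambda,\eps)$ such that, along every branch,
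\begin{equation}\label{Potter}
C^{-1}e^{(3\lambda^2-\eps)t_k}\le\Gamma_\lambda(s_0)/\Gamma_\lambda(s_k)\le Ce^{(3\lambda^2+\eps)t_k}.
\end{equation}

\subsection{Two points}
From now on all polygons lie in $\D$, which by scaling is no restriction. Along the branch to $x$,
$$M_k(x):=\EE[h(x)\,|\,s_0,\dots,s_k]=u_k+H(s_k)$$
is a martingale. Its steps are bounded by a universal constant. This follows from Lemma \ref{moment} and Theorem \ref{green} (i), since every possible step has probability at least $1/2$.

For sites $x,y\in D$, let $\sigma$ be the last index at which their branches agree. The state $s_k$ determines whether $\sigma=k$, so $\sigma$ is a stopping time. In $s_\sigma$, either one of $x,y$ is the apex, or a step (S2) separates them. In both cases $h(x)$ and $h(y)$ are conditionally independent. So
\begin{equation}\label{cov}
\Cov(h(x),h(y))=\EE[(M_\sigma(x)-M_0(x))(M_\sigma(y)-M_0(y))].
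\end{equation}

Let $x\ne y$ and $\rho=d\wedge|x-y|$. Since $y\in D_\sigma$, Lemma \ref{shrink} gives
\begin{equation}\label{tail}
\PP[d_\sigma<\rho/K]\le CK^{-c}.
\end{equation}
In particular, $\EE[t_\sigma]\le C+\log(d/\rho)$. For $x=y$ we have $t_\sigma\le C+\log R$. Given the past, the oscillation of $M_k(x)$ between $\tau(j)$ and $\tau(j+1)$ has uniformly bounded moments of all orders. By orthogonality of martingale increments, $\EE[(M_\sigma(x)-M_0(x))^2]\le C(1+\EE[t_\sigma])$. Thus
\begin{equation}\label{log}
|\Cov(h(x),h(y))|\le C\Big(1+\log^+\frac1{|x-y|\vee\delta}\Big).
\end{equation}
If $|x-y|$ is bounded below, then $t_\sigma$ has a uniform exponential tail by (\ref{tail}). In that case $\max_{k\le\sigma}|M_k(x)-M_0(x)|$ has uniformly bounded moments of all orders, and the same holds for $y$. This supplies the uniform integrability in the next two proofs.

\begin{Lemma}\label{neck}
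Fix $\eps>0$. Consider a sequence of states and sites $x,y$ at distance at least $\eps$ from the boundary. If $\delta\to0$ and $G_D(x,y)\to0$, then $\Cov(h(x),h(y))\to0$.
\end{Lemma}
\begin{proof}
Note that eventually $|x-y|\ge\eps/2$. Map $D$ onto the strip $\{0<\Imm z<\pi\}$ so that $x$ and $y$ go to $-L+i\pi/2$ and $L+i\pi/2$. Then $L\to\infty$. After exchanging $x$ and $y$ if necessary, we may assume that the image of $m$ has real part in $[-\infty,0]$. Since $\Area(D)\le\pi$, the length-area inequality gives a vertical crosscut with real part in $(1,L/2)$ whose preimage $I$ has length at most $C/\sqrt L$. The crosscut $I$ separates $m$ and $x$ from $y$.

Let $\ell=C/\sqrt L+10\delta$. Consider the annulus with radii $\ell$ and $\sqrt\ell$ around an endpoint of $I$. With probability tending to $1$, it contains a white circuit, and a black circuit around the white one. Here we use the colors of the whole lattice. Some arc $I_1$ of the white circuit is a crosscut of $D$ that separates $I$ from $y$. Some arc $I_2$ of the black circuit is a crosscut that separates $I_1$ from $y$.

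Choose a boundary edge $b'$ on the same side of $I_2$ as $y$, and recolor $\pa D$ for the chordal exploration from $b$ to $b'$. This exploration agrees with the branch to $y$ until it crosses $I_2$. It can cross $I_1$ only through the edge at the black endpoint of $I_1$. It can cross $I_2$ only through the edge at the white endpoint of $I_2$. So the triangles that it visits between these crossings lie between $I_1$ and $I_2$ and join the two boundary arcs. They separate $x$ from $y$.

It follows that $D_\sigma$ contains the component of $D\sem I_2$ that contains $y$. Since $\diam I_2\to0$, Beurling's estimate gives $\crad_{D_\sigma}(y)/\crad_D(y)\to1$ in probability. By Proposition \ref{SLE} and Theorem \ref{green} (i), $M_\sigma(y)-M_0(y)\to0$ in probability, and hence in $L^2$. Now use (\ref{cov}) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{Theorem}\label{two}
Fix $\eps>0$. As $\delta\to0$,
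$$\Cov(h(x),h(y))-6G_D(x,y)\to0,$$
uniformly over all states in $\D$ and all sites $x,y\in D$ at distance at least $\eps$ from each other and from $\pa D$.
\end{Theorem}
\begin{proof}
It suffices to consider a sequence along which $G_D(x,y)$ has a limit $G$, and $\phi_0(y)/\phi_0(m)$ has a limit $w$. By Lemma \ref{neck} we may assume that $G>0$. Fix $\eta\in(0,G)$. Let $\sigma'$ be the minimum of $\sigma$ and the first $k$ with $G_{D_k}(x,y)\le\eta$. Then
$$\Cov(h(x),h(y))=\EE[(M_{\sigma'}(x)-M_0(x))(M_{\sigma'}(y)-M_0(y))]+\EE[\Cov(h(x),h(y)\,|\,s_{\sigma'})].$$

By (\ref{tail}), the distances from $x$ and $y$ to $\pa D_\sigma$ are bounded below in probability. So Lemma \ref{det} (iii) gives $G_{D_\sigma}(x,y)\to0$ in probability, and $G_{D_{\sigma'}}(x,y)\le\eta$ with probability tending to $1$.

The function $t\mapsto G_{\D_t}(0,w)$ is strictly decreasing. By Proposition \ref{SLE}, (\ref{u-phi}) and Theorem \ref{green} (i), the two increments in the first term converge jointly in law to $W_S$ and $U_S(w)-U_0(w)$. By Lemma \ref{Ito}, the first term tends to $6(G-\eta)$.

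The conditional covariance in the second term is bounded, by (\ref{log}). The lower bounds on the distances to the boundary do not depend on $\eta$. So by Lemma \ref{neck}, the second term tends to $0$ when first $\delta\to0$ and then $\eta\to0$.
\end{proof}

\section{Scaling Limits}\label{sec-limit}
\subsection{The field}
Start from a finite family of states with disjoint polygons in $\D$. The \emph{$\eps$-exploration} performs steps one at a time, in an order given by some fixed rule, but never steps from a state of diameter less than $\eps$. Let $(\F_k)$ be its filtration. Let $O_k$ be the union of the polygons present after $k$ steps, and let $k_\eps$ be the total number of steps.

Suppose that $B(x,\rho)\subset O_0$ and $\rho\le\eps/3$. A polygon of diameter at least $\eps$ is not contained in $B(x,\rho)$. So Lemma \ref{shrink} gives
\begin{equation}\label{thin}
\PP[\dist(x,\C\sem O_{k_\eps})<\rho/K-\delta]\le CK^{-c}.
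\end{equation}

\begin{Theorem}\label{CLT}
For each $\delta$, take a family as above, with union $O^\delta$. Let $f$ be bounded and measurable, and vanish outside $\D$. Suppose that $\iint f(z)G_{O^\delta}(z,w)f(w)\,dz\,dw\to v$, and that
\begin{equation}\label{area}
\lim_{\rho\to0}\limsup_{\delta\to0}\Area\{z:f(z)\ne0,\ \dist(z,\C\sem O^\delta)<\rho\}=0.
\end{equation}
Then $X=\int f(h-\EE h)\,dz$ converges in law to a centered normal variable with variance $6v$.
\end{Theorem}
\begin{proof}
Fix $\eps>0$, and along the $\eps$-exploration define
$$M_k=\EE[X|\F_k],\qquad V_k=\Var(X|\F_k),\qquad E_k=6\iint f(z)G_{O_k}(z,w)f(w)\,dz\,dw.$$
The process $E_k$ is nonnegative and decreasing, because $G_{O_k}-G_{O_{k+1}}$ is a positive semidefinite kernel.

Choose $\rho_\delta\to0$ so slowly that $\rho_\delta/\delta\to\infty$, and that Theorem \ref{two} still holds for distances at least $\rho_\delta/2$. Call $z$ \emph{bad} at time $k$ if $f(z)\ne0$ and $\dist(z,\C\sem O_k)<\rho_\delta$. By (\ref{thin}) and (\ref{area}), the expected area of the bad set at time $k_\eps$ tends to $0$. So there is $\alpha_\delta\to0$ such that this area exceeds $\alpha_\delta$ with probability $o(1)$. Let $k_*$ be the minimum of $k_\eps$ and the first time that the bad area exceeds $\alpha_\delta$.

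There is a deterministic $a=a_\delta\to0$ such that, up to time $k_*$,
\begin{equation}\label{close}
|V_k-E_k|\le a,\qquad|M_k-M_{k-1}|\le a,\qquad|E_k-E_{k-1}|\le a.
\end{equation}
To check this, recall that a step changes distances to the boundary by at most $\delta$. For points that are not bad before the step, use Theorem \ref{two}, Theorem \ref{green} (i) and Lemma \ref{det} (ii, iii). For points in different polygons, both the covariance and the Green's function vanish. The bad points, and the pairs at distance less than $\rho_\delta$, contribute $o(1)$. This follows from (\ref{log}), the inequality $G_{O_k}\le G_\D$, and the boundedness of the steps of $M_k(x)$.

Let $\langle M\rangle$ be the predictable quadratic variation. Then $Y=\langle M\rangle+V$ is a martingale. Up to $k_*$ it is within $a$ of $A=\langle M\rangle+E$, and its steps are at most $4a$ (we may assume $a\le1$). The total variation $\|A\|$ of $A$ up to $k_*$ is at most $\langle M\rangle_{k_*}+E_0$, which has bounded mean by (\ref{log}).

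Sample $Y$ at the successive times at which it has moved by at least $4a$, and at $k_*$. Every sampled increment is at most $8a$ in absolute value. During each of them except possibly the last, $A$ moves by at least $2a$. By orthogonality,
$$\EE[(Y_{k_*}-Y_0)^2]\le64a^2\Big(1+\frac{\EE\|A\|}{2a}\Big)\to0.$$
Hence $\langle M\rangle_{k_*}-(E_0-E_{k_*})\to0$ in probability.

At time $k_\eps$ all polygons have diameter less than $\eps$. So $E_{k_\eps}$ and $V_{k_\eps}$ are at most $C\|f\|_\infty^2\,\eps^2\log(2/\eps)$ for $\eps\le1$. Now let $\eps=\eps_\delta\to0$ slowly. Then $\langle M\rangle_{k_*}\to6v$ and $X-M_{k_*}\to0$ in probability, while the steps of $M$ up to $k_*$ tend to $0$ uniformly. The martingale central limit theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (A)]
For a smooth $f$, apply Theorem \ref{CLT} to $f{\bf 1}_D$ and $O^\delta=D^\delta$. Its hypotheses hold because the $D^\delta$ exhaust $D$. By linearity, this gives convergence of the finite-dimensional distributions.

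The squared $H^{-p}$ norm is a quadratic form whose Bessel kernel is positive, and is integrable against $1+\log^+(1/|z|)$. So (\ref{log}) gives $\sup_\delta\EE\|\Phi^\delta\|^2_{H^{-p}}<\infty$ for every $p>0$. Since the supports lie in $\lin\D$, Rellich's theorem gives tightness in each of these spaces.
\end{proof}

\begin{Corollary}\label{IG}
In the setting of Theorem \ref{main}, consider the branches to sites $x^\delta\to z\in D$. Suppose that the maps $\phi_0/\phi_0(m)$ converge to a conformal map $\varphi:D\to\D$. Let $(W,\Phi)$ be any subsequential limit in law of $(u_{\tau(\cdot)}-u_0,\Phi^\delta)$. For each $t$, conditionally on $W|_{[0,t]}$, the restriction of $\Phi\circ\varphi^{-1}$ to $\D_t$ is a GFF on $\D_t$ plus $(U_t-U_0)/\sqrt6$.
\end{Corollary}
\begin{proof}
Condition on the branch up to $\tau(t)$. By Theorem \ref{green} (i), (\ref{u-phi}) and Proposition \ref{SLE}, the conditional mean converges to the stated function, locally uniformly in $\D_t$. For the fluctuation, apply Theorem \ref{CLT} to $s_{\tau(t)}$ and to test functions with compact support in $\varphi^{-1}(\D_t)$.
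\end{proof}

This is the conditional law that defines the coupling of the field with an SLE$_6$ counterflow line in \cite{MS1,MS4}, where $\chi=1/\sqrt6$.

\subsection{The measures}
Fix $\gamma\in(0,2)$ and $\beta\in(\gamma^2/2,2)$. Let $\lambda=\gamma/\sqrt6$, so that $3\lambda^2=\gamma^2/2$. Let $N(x)=e^{\lambda h(x)}/\EE[e^{\lambda h(x)}]$, which is the density of $\mu^\delta_\gamma$. Along the branch to $x$, its conditional expectation is
\begin{equation}\label{Nk}
N_k(x)=e^{\lambda(u_k-u_0)}\Gamma_\lambda(s_k)/\Gamma_\lambda(s_0).
\end{equation}
Let $\QQ_x$ be the measure $\PP$ weighted by $N(x)$. Under $\QQ_x$ the branch is again a Markov chain. For $K\ge1$, let $A_K(x)$ be the event that
$$N_k(x)\le K(\diam D_k)^{-\beta},\qquad0\le k\le n.$$

\begin{Lemma}\label{good}
As $K\to\infty$, $\QQ_x[A_K(x)]\to1$ uniformly in $\delta$ and $x$.
\end{Lemma}
\begin{proof}
Fix $\nu\in(0,1)$ with $\nu\beta>\gamma^2/2$. It suffices to show that, with $\QQ_x$-probability uniformly close to $1$ for large $K'$,
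\begin{equation}\label{both}
N_k(x)\le K'e^{\nu\beta t_k}\quad\mbox{and}\quad\diam D_k\le K'e^{-\nu t_k},\qquad0\le k\le n.
\end{equation}

Let $p>0$, and let $N'_k$ be the martingale (\ref{Nk}) with $(1+p)\lambda$ in place of $\lambda$. By (\ref{Potter}), for any $\eps>0$,
$$N_k(x)^{1+p}\le CN'_k\exp\big((p(1+p)\gamma^2/2+\eps)t_k\big).$$
Choose $p$ and then $\eps$ small. Then $\EE[N_{\tau(j)}(x)^{1+p}]\le Ce^{(p\nu\beta-c)j}$. Since $N_k(x)^p$ is a $\QQ_x$-submartingale, Doob's inequality gives
$$\QQ_x\Big[\max_{k\le\tau(j+1)}N_k(x)>K'e^{\nu\beta j}\Big]\le C(K')^{-p}e^{-cj}.$$
Summing over $j\ge0$ gives the first inequality of (\ref{both}).

By Lemma \ref{shrink}, there is a constant $t$ such that $\PP[D_{\tau(t)}\subset B(x,d)]\ge1/2$ for every state with $R$ large. By (\ref{Potter}) and Lemma \ref{moment}, $\log N_{\tau(t)}(x)$ is tight under $\PP$. So the same event has $\QQ_x$-probability at least some $c>0$.

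Apply this bound repeatedly, starting at $\tau(\nu j)$. One success reduces the diameter to at most $8e^{-\nu j}$. Before $t_k$ reaches $j$ there are at least $c(1-\nu)j-C$ trials, since only a bounded number of the last trials can have small $R$. Hence
$$\QQ_x[\mbox{there is $k$ with }t_k\ge j\mbox{ and }\diam D_k>8e^{-\nu j}]\le Ce^{-cj}.$$
Sum this over $j\ge J$, and use $\diam D_k\le2$ when $t_k<J$. For large $J$ this gives the second inequality of (\ref{both}).
\end{proof}

Let $N^\eps(x)=\EE[N(x)|\F_{k_\eps}]$.

\begin{Lemma}\label{L1}
For fixed $\eps\in(0,1]$, the variables $N^\eps(x)$ are uniformly integrable as $\delta$ and $x$ vary. For every bounded $f\ge0$,
$$\lim_{\eps\to0}\limsup_{\delta\to0}\EE\Big|\mu^\delta_\gamma(f)-\int fN^\eps\,dz\Big|=0.$$
\end{Lemma}
\begin{proof}
One step at most doubles the positive martingale $N_k(x)$. So $N^\eps(x)\le2K\eps^{-\beta}$ on $A_K(x)$, and
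$$\EE[N^\eps(x);N^\eps(x)>2K\eps^{-\beta}]=\QQ_x[N^\eps(x)>2K\eps^{-\beta}]\le\QQ_x[A_K(x)^c].$$
With Lemma \ref{good}, this proves uniform integrability.

Let $X(x)=N(x){\bf 1}_{A_K(x)}$. Let $\sigma$ be as in (\ref{cov}). We have $\diam D_\sigma\ge|x-y|\vee\delta$. By conditional independence at time $\sigma$,
$$\EE[X(x)X(y)]\le\EE\big[N_\sigma(x)N_\sigma(y);N_\sigma(y)\le K(|x-y|\vee\delta)^{-\beta}\big]\le K(|x-y|\vee\delta)^{-\beta}.$$
Given $\F_{k_\eps}$, the variables $X(x)$ and $X(y)$ are independent if $|x-y|\ge\eps$. Since $\beta<2$, for $\delta<\eps$ the expected conditional variance of $\int fX\,dz$ is at most $C\|f\|_\infty^2K\eps^{2-\beta}$. So the expectation in the statement is at most
$$C\|f\|_\infty\Big(\sup_x\QQ_x[A_K(x)^c]+(K\eps^{2-\beta})^{1/2}\Big).$$
Let $\eps\to0$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (B)]
For $j\ge1$, let $O_j^\delta$ be the final open set of the $(1/j)$-exploration. Let $a_j^\delta$ be the conditional mean of $\Phi^\delta$ given that exploration. The variables
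$$\Phi^\delta,\qquad\mu^\delta_\gamma,\qquad(\lin\D\sem O_j^\delta,\ a_j^\delta)_{j\ge1}$$
are tight, where we use $H^{-1}$ for fields and the Hausdorff metric for compact sets. Pass to a subsequence and a Skorokhod representation in which they converge almost surely. Denote the limits by $\Phi$, $\mu$ and $(\lin\D\sem O_j,a_j)_{j\ge1}$. Since $\EE\mu^\delta_\gamma$ is at most Lebesgue measure on $D$, $\mu$ is carried by $D$. We must show that $\mu$ is the Liouville measure of $\Phi$.

By (\ref{thin}), a.s.\ $O_j$ has full area in $D$. So (\ref{area}) holds for $O_j^\delta$ whenever $f$ vanishes outside $D$. The complements of the $O_j^\delta$ are connected. Hence their Green's functions and conformal radii converge to those of $O_j$, at points of $O_j$. Let $\mathcal G_j$ be the $\sigma$-algebra generated by $(O_i,a_i)$, $i\le j$. Theorem \ref{CLT}, applied conditionally on the $(1/j)$-exploration, shows that given $\mathcal G_j$, the field $\Phi-a_j$ is a GFF on $O_j$. The components of $O_j$ have diameter at most $1/j$. So $a_j\to\Phi$ in $L^2$ on every test function, and $\Phi$ is measurable with respect to $\bigvee_j\mathcal G_j$.

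By Theorem \ref{green} (i), on compact subsets of $O_j$ the function $a_j^\delta$ is within $o(1)$ of $(u_{s'}-u_s)/\sqrt6$. Here $s$ is the initial state, and $s'$ is the final state that contains the point. These functions are harmonic, and by Koebe's distortion theorem their gradients are locally bounded. Thus $a_j$ is harmonic on $O_j$, and $a_j^\delta\to a_j$ locally uniformly there. By (\ref{Nk}) and Theorem \ref{green} (ii),
$$N^{1/j}(z)\to\nu_j(z):=e^{\gamma a_j(z)}\Big(\frac{\crad_{O_j}(z)}{\crad_D(z)}\Big)^{\gamma^2/2},\qquad z\in O_j.$$
Fix $f\ge0$ in $C_c(D)$. By Lemma \ref{L1} and Fatou's lemma,
\begin{equation}\label{nu}
\EE\int f\nu_j\,dz=\int f\,dz,\qquad\lim_{j\to\infty}\EE\Big|\mu(f)-\int f\nu_j\,dz\Big|=0.
\end{equation}

If $\rho<\dist(z,\C\sem O_j)$, the conditional expectation given $\mathcal G_j$ of the exponential in (\ref{GMC}) is exactly $\nu_j(z)$. Letting $\rho\to0$, we get
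$$\EE[\mu_\gamma(f)|\mathcal G_j]\ge\int f\nu_j\,dz.$$
By (\ref{nu}) both sides have the same mean, so equality holds. By martingale convergence, $\int f\nu_j\,dz\to\mu_\gamma(f)$ as $j\to\infty$. Comparing with (\ref{nu}), we get $\mu(f)=\mu_\gamma(f)$ a.s. This identifies every subsequential limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (C)]
By Theorem \ref{green} (i) and (\ref{Potter}), for every $\gamma>0$,
\begin{equation}\label{exp}
\EE[e^{\gamma\Phi^\delta(x)}]\le\delta^{-\gamma^2/2-o(1)}
\end{equation}
uniformly in $x$. The matching lower bound holds uniformly on compact subsets of $D$.

Let $\gamma>2$. By Markov's inequality, $\PP[\Phi^\delta(x)>\gamma\log(1/\delta)]\le\delta^{\gamma^2/2-o(1)}$. There are $O(\delta^{-2})$ sites, so the upper bound on the maximum follows.

Now let $0<2p<\gamma<2$. For $x$ in a compact subset of $D$, (\ref{exp}) and its lower bound give
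$$\QQ_x[\Phi^\delta(x)\le(\gamma-2p)\log(1/\delta)]\le\delta^{-p(\gamma-2p)}\frac{\EE[e^{(\gamma-p)\Phi^\delta(x)}]}{\EE[e^{\gamma\Phi^\delta(x)}]}=\delta^{3p^2/2+o(1)}.$$
So the expected $\mu^\delta_\gamma$-mass of the cells on which $\Phi^\delta\le(\gamma-2p)\log(1/\delta)$ tends to $0$. By (B), the total mass converges in law to $\mu_\gamma(D)>0$. Hence $\max_x\Phi^\delta(x)>(\gamma-2p)\log(1/\delta)$ with probability tending to $1$. Let $\gamma\uparrow2$ and $p\downarrow0$.
\end{proof}

\end{document}
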